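# The exact exponent of list-decodable and high-breakdown linear regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider linear regression with standard Gaussian covariates in $\mathbb R^d$ when only a fixed fraction $\alpha$ of the data is genuine. Known efficient algorithms use $d^{\tilde O(1/\alpha^2)}$ samples or more, and the best known statistical query (SQ) lower bound is $d^{\Omega(1/\sqrt\alpha)}$. We close this gap. A polynomial-time algorithm succeeds with $O(d^{\lfloor1/\alpha\rfloor}\log d)$ samples, and SQ and low-degree lower bounds match it up to logarithmic factors for every $\alpha\in(0,1)$. For $k$-sparse regression, $d$ is replaced by $\min(k^2,d)$. We also find the exponent when the adversary chooses which samples to replace. It rises from 1 to 5 as the corrupted fraction approaches $1/2$. Finally, we show that the threshold $0.239$ of $\ell_1$ regression is a computational threshold for sparse recovery from corrupted responses.

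## 1. Introduction

### 1.1 The problem

Fix $\alpha\in(0,1)$, and let $d\ge3$ and $1\le k\le d$. A *pool* of independent $N(0,I_d)$ vectors is drawn. An adversary sees the pool and chooses a $k$-sparse vector $\beta$. It then produces $n$ pairs $(x_i,y_i)$. On an unknown set $G$ of $\lceil\alpha n\rceil$ indices, the $x_i$ are distinct members of the pool and
$$y_i=\langle x_i,\beta\rangle+\xi_i,\qquad \sum_{i\in G}|\xi_i|\le\sigma n .$$
All other pairs are arbitrary. There are two standard models.

* **Additive contamination.** The pool has $\lceil\alpha n\rceil$ vectors, so the adversary only adds points. For $\alpha\le1/2$ this is *list-decodable regression*.
* **Strong contamination.** The pool has $n$ vectors, so the adversary also chooses which to discard.

The goal is to output a short list containing a vector within $O(\sigma)$ of $\beta$. For $\alpha>1/2$ the list should have one element. The dense problem is the case $k=d$.

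### 1.2 Best previous results

**List decoding.** Karmalkar, Klivans and Kothari [KKK19] and Raghavendra and Yau [RY20] gave algorithms with $d^{O(1/\alpha^4)}$ samples and $d^{O(1/\alpha^8)}$ time. In the noiseless case, the results of Bakshi and Kothari [BK21] give $d^{\tilde O(1/\alpha^2)}$ samples. Diakonikolas, Kane, Pensia, Pittas and Stewart [DKPPS21] asked for the complexity of the problem. They showed that $O(d/\alpha^3)$ samples suffice with unlimited computation, and they proved SQ and low-degree lower bounds of $d^{\Omega(1/\sqrt\alpha)}$.

**A minority of outliers.** For a sufficiently small constant fraction of outliers, efficient algorithms use $\tilde O(d)$ samples [DKS19], or $\tilde O(k^2)$ in the sparse case [BDLS17, LSLC20]. There is evidence that $k^2$ is necessary when covariates are corrupted [BB20]. For fractions near $1/2$, the efficient algorithms I know of are the list decoders above.

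**Corrupted responses only.** Dwork, McSherry and Talwar [DMT07] and Karmalkar and Price [KP19] showed that $\ell_1$ regression tolerates corruption fractions up to
$$\eta_*=2\big(1-\Phi(\sqrt{2\log2})\big)\approx0.239$$
and no further. In the sparse case it needs only $O(k\log(ed/k))$ samples [KP19]. Karmalkar and Price asked whether a polynomial-time algorithm can tolerate every fraction below $1/2$.

### 1.3 New results

Let $Z\sim N(0,1)$, with density $\varphi$ and distribution function $\Phi$. Let $h_0,h_1,\dots$ be the orthonormal Hermite polynomials, and put
$$K_m(r,z)=\sum_{j=0}^m h_j(r)h_j(z),\qquad K_m(z)=K_m(z,z).$$
Define
$$\Gamma_m(\alpha)=\begin{cases}\alpha\,\mathbb EK_m(Z)=\alpha(m+1)&\text{(additive)},\\[2pt] \min\{\mathbb E[a(Z)K_m(Z)]:\ 0\le a\le1,\ \mathbb Ea(Z)=\alpha\}&\text{(strong)}.\end{cases}$$
For $m\ge1$ the minimum is attained by $a=\mathbf 1\{K_m\le M\}$, where $M$ is the $\alpha$-quantile of $K_m(Z)$. Set
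$$\ell=\ell(\alpha)=\min\{m\ge1:\Gamma_m(\alpha)>1\},\qquad \kappa=\min(k^2,d).$$

In the additive model, $\ell=\lfloor1/\alpha\rfloor$. In the strong model, Section 5 shows that $\ell\sim\pi/(2\alpha^2)$ as $\alpha\to0$. It also gives the following values, with rounded endpoints.

| corrupted fraction $1-\alpha$ | $(0,.262)$ | $[.262,.359)$ | $[.359,.431)$ | $[.431,.481)$ | $[.481,.521)$ |
|---|---|---|---|---|---|
| $\ell$ | 1 | 2 | 3 | 4 | 5 |

**Theorem 1 (algorithm).** Fix $\alpha$ and either model. There are a constant $C=C(\alpha)$ and a deterministic algorithm with the following property. Suppose
$$n\ge C\min\{d^{\ell}\log d,\ (k\log d)^{2\ell}\}.$$
Then, with probability at least $0.99$ over the pool, the following holds for every choice of the adversary. Given the data, $k$, the noise bound $\sigma>0$ and a bound $R\ge\|\beta\|$, the algorithm outputs at most $\lfloor1/\alpha\rfloor$ vectors, one of which is within Euclidean distance $C\sigma$ of $\beta$.

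The algorithm runs in polynomial time. It solves at most $C\log(2+R/\sigma)$ linear programs, semidefinite programs and singular value decompositions, each of size $(nd^\ell)^{O(1)}$.

For the lower bounds, recall that a statistical query of tolerance $\tau$ returns the expectation of a chosen $[-1,1]$-valued function of $(x,y)$, up to an adversarial error $\tau$. It corresponds to about $\tau^{-2}$ samples.

**Theorem 2 (matching lower bounds).** Fix $\alpha$, either model, and any $\sigma>0$. There is a constant $C=C(\alpha,\sigma)$ such that for all $k,d$ there are a prior $\pi$ on $k$-sparse unit vectors, laws $P_v$ of $(x,y)$, and a law $Q$ under which $x\sim N(0,I_d)$ is independent of $y$, with the following properties.

**(a)** With probability tending to one as $n\to\infty$, $n$ independent samples from $P_v$ form an instance of the model with $\beta=v$ and $N(0,\sigma^2)$ noise.

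**(b)** Let $p$ be an integer with $2\ell\le p\le\sqrt\kappa/12$, and let $v\sim\pi$. Suppose an algorithm makes at most $B$ statistical queries to $P_v$ of tolerance $\tau\ge C(p^2/\kappa)^{\ell/2}$ and outputs at most $B$ vectors. Against a suitable oracle, the probability that one of them is within $1/2$ of $v$ is at most $3Be^{-p}$.

**(c)** Let $\mathbb P=\mathbb E_{v\sim\pi}P_v^{\otimes n}$ and $\mathbb Q=Q^{\otimes n}$. Let $\Psi\in L^2(\mathbb Q)$ be a polynomial of degree at most $D$ in the covariates, with arbitrary dependence on the responses. Then
$$(\mathbb E_{\mathbb P}\Psi-\mathbb E_{\mathbb Q}\Psi)^2\le\Big(e^{Cn(D^2/\kappa)^\ell}-1\Big)\operatorname{Var}_{\mathbb Q}\Psi .$$

Taking $p$ and $D$ polylogarithmic in $d$, both bounds place the barrier at $\kappa^\ell/\operatorname{polylog}(d)$ samples. Theorem 1 uses $\kappa^\ell\operatorname{polylog}(d)$ samples, and its error is below $1/2$ when $\sigma$ is a small constant.

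**Theorem 3 (the threshold $0.239$).** For every $\sigma>0$, parts (b) and (c) of Theorem 2 hold with $\ell=1$ for laws $P_v$ of the following kind. The covariate $x\sim N(0,I_d)$ is uncorrupted, and $y=\langle x,v\rangle+N(0,\sigma^2)$ outside an event of probability $\eta_*$.

These results answer the question of Karmalkar and Price in two ways. Every fraction below $1/2$ can be tolerated in polynomial time with $O((k\log d)^{10})$ samples. But above $\eta_*$, SQ and low-degree algorithms need about $\min(k^2,d)$ samples rather than about $k$. Theorem 1 attains that bound up to the fraction $0.2615$.

**Scope.** The fraction $\alpha$ is fixed and the constants are not optimized. In particular, I do not claim the error constant $O(1/\alpha)$ of [KKK19]. The lower bounds are unconditional in the two stated models. As usual, they are evidence of hardness for general algorithms and not a proof of it; see [JV26] for a problem where the low-degree prediction fails.

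### 1.4 The idea and its sources

The starting point is the paper of Katayama and Fujisawa [KF15]. Following She and Owen [SO11], they give each observation a penalized outlier parameter and alternate between updating these parameters and the coefficients. They analyze the iterates directly, using a bound on the design that is uniform over both sets of rows and sparse directions. This *doubly restricted* bound yields a geometrically decaying algorithmic error plus a statistical error. Their contraction needs the bound to be small, so outliers must be few.

We run the same scheme on Hermite tensors of the covariates. There the doubly restricted quantity only needs to be bounded by a constant (Lemma 6). An $\ell_1$ penalty on the outlier parameters then keeps almost every inlier, however many outliers there are. What remains is a bounded number of candidate directions, and we try all of them.

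Other ingredients have the following sources.

* The function $1/K_m$ is the classical Christoffel function. Li [Li26] recently used it to study degree barriers for robust halfspace learning.
* Extracting directions from response-dependent Hermite moments appears in [DPLB24, DIKR25].
* Dimension-free Frobenius bounds under a majority of outliers appear in [BK21].
* Iterating on a list of candidates appears in [RY20, DKKLP25]. Our pruning step adapts the packing argument of [DKPPS21].
* The lower bounds use hidden-direction distributions and moment duality [DKS17, DKS19, DKPPS21], with standard SQ and low-degree calculations [FGRVX17, KWB19].

## 2. The score and the good events

In Sections 2 and 3, $K=K_\ell$, and constants depend only on $\alpha$ unless stated otherwise. We use Gaussian hypercontractivity: a polynomial $P$ of degree $j$ in independent Gaussians satisfies $\|P\|_{L^p}\le(p-1)^{j/2}\|P\|_{L^2}$ for $p\ge2$.

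### 2.1 The score

Define
$$f(r,z)=K(r,z)^2/K(r)\ \ge0 .$$
For fixed $r$ this has Gaussian mean one in $z$. On the diagonal $r=z$ it equals $K(z)$, whose mean is $\ell+1$.

**Lemma 4.**

(a) $f(r,z)=1+\sum_{j=1}^{2\ell}c_j(r)h_j(z)$, where $|c_j(r)|\le3^\ell$.

(b) $f(r,z)\ge K(z)\,(1-\sqrt\ell\,|r-z|)_+$.

*Proof.* (a) The polynomial $P=K(r,\cdot)/\sqrt{K(r)}$ has degree at most $\ell$, and $\mathbb EP(Z)^2=1$. Hence the constant coefficient of $P^2$ is 1. Also $|c_j(r)|=|\mathbb E P^2h_j|\le\|P\|_{L^4}^2\le3^\ell$.

(b) Let $\mathbf h=(h_0,\dots,h_\ell)$. Since $h_j'=\sqrt j\,h_{j-1}$, we have $\|\mathbf h'\|\le\sqrt\ell\,\|\mathbf h\|$. So the curve $\mathbf h/\|\mathbf h\|$ has speed at most $\sqrt\ell$. The angle $\vartheta$ between $\mathbf h(r)$ and $\mathbf h(z)$ is therefore at most $\sqrt\ell\,|r-z|$. Finally, $f(r,z)=K(z)\cos^2\vartheta$ and $\cos^2\vartheta\ge1-\vartheta$. ∎

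Let $\mathcal E_1(s,\varepsilon)$ be the following event: for every $s$-sparse unit vector $v$, the empirical distribution function of $\langle x,v\rangle$ over the pool is uniformly within $\varepsilon$ of $\Phi$. On this event, integration by parts shows that the pool average of $\psi(\langle x,v\rangle)$ is within $\varepsilon V$ of $\mathbb E\psi(Z)$ whenever $\psi$ is continuous with total variation $V$.

**Lemma 5.** There are constants $\mu,\varepsilon_0,\theta_0\in(0,1/4]$ such that the following holds on $\mathcal E_1(s,\varepsilon_0)$. Let $v$ be an $s$-sparse unit vector, and put $z_i=\langle x_i,v\rangle$. Let $r\in\mathbb R^n$, $\gamma\in[0,1]^n$ and $e_i\ge0$ satisfy
$$|r_i-z_i|\le\theta_0|z_i|+e_i\ \ (i\in G),\qquad\sum_{i\in G}e_i\le\theta_0n,\qquad\sum_{i\in G}\gamma_i\le\theta_0n .$$
Then
$$\frac1n\sum_{i=1}^n(1-\gamma_i)f(r_i,z_i)\ge1+\mu .$$

*Proof.* Put $g=\min(K,M)$, and let $V<\infty$ be its total variation. We first choose $M$ and $\mu>0$ so that
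$$\frac1n\sum_{i\in G}g(z_i)\ge1+2\mu-\varepsilon_0V.\tag{1}$$

In the additive model $\alpha\,\mathbb EK(Z)>1$. So $\alpha\,\mathbb Eg(Z)>1$ for large $M$, and (1) follows.

In the strong model let $M$ be the $\alpha$-quantile of $K(Z)$. Since $M-g\ge0$,
$$\frac1n\sum_{i\in G}g(z_i)\ge\alpha M-\frac1n\sum_{x\in\text{pool}}\big(M-g(\langle x,v\rangle)\big)\ge\alpha M-\mathbb E\big(M-g(Z)\big)-\varepsilon_0V .$$
The right side equals $\Gamma_\ell(\alpha)-\varepsilon_0V$, and $\Gamma_\ell(\alpha)>1$. This gives (1).

For $i\in G$, Lemma 4(b) and $0\le g\le M$ give
$$(1-\gamma_i)f(r_i,z_i)\ge g(z_i)-M\gamma_i-M\min(1,\sqrt\ell\,\theta_0|z_i|)-M\sqrt\ell\,e_i .$$
The terms with $i\notin G$ are nonnegative. So the average in the lemma is at least
$$1+2\mu-\varepsilon_0V-M(\theta_0+2\sqrt\ell\,\theta_0+2\varepsilon_0).$$
Take $\varepsilon_0$ and $\theta_0$ small. ∎

### 2.2 A doubly restricted bound for Hermite tensors

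Let $H_j(x)$ be the symmetric tensor of order $j$ such that $\langle H_j(x),v^{\otimes j}\rangle=h_j(\langle x,v\rangle)$ for all unit $v$. For $j\ge1$ and $x\sim N(0,I_d)$, it has mean zero, and $\mathbb E\langle A,H_j(x)\rangle^2\le\|A\|_F^2$ for every tensor $A$.

Given a sparsity level $s$, we use one of two families of norms on tensors of order $j$.

* **Dense choice:** $N_j(T)$ is the operator norm of $T$ viewed as a $d^{\lfloor j/2\rfloor}\times d^{\lceil j/2\rceil}$ matrix.
* **Sparse choice:** $N_j(T)$ is $s^{j/2}$ times the largest absolute entry of $T$.

In both cases,
$$|\langle T,v^{\otimes j}\rangle|\le N_j(T)\quad\text{for all $s$-sparse unit vectors }v.\tag{2}$$

For $\delta>0$ define the norm
$$\|T\|_{(j)}=\min_S\big\{\|S\|_F+\delta^{-1}N_j(T-S)\big\}.$$
Write $x_i^\circ$ for the pool vectors, and let $\mathcal E_2$ be the event
$$\sum_{j=1}^{2\ell}\ \max_{|a_i|\le1}\Big\|\frac1n\sum_ia_iH_j(x_i^\circ)\Big\|_{(j)}\le1000\,\ell .$$
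The key point is that the right side does not depend on $\delta$.

**Lemma 6.** For all $\delta,\varepsilon>0$ there is $C'=C'(\alpha,\delta,\varepsilon)$ with the following property. If $n\ge C'd^\ell\log d$ for the dense choice, or $n\ge C'(s\log d)^{2\ell}$ for the sparse choice, then $\mathcal E_1(s,\varepsilon)\cap\mathcal E_2$ has probability at least $0.99$.

*Proof.* Halfspaces with $s$-sparse normals have VC dimension $O(\min(s\log d,d))$. By the VC inequality, $\mathcal E_1$ fails with probability at most $0.005$.

For $\mathcal E_2$ we may enlarge the pool to $n$ vectors. By duality, $\|T\|_{(j)}=\max_{A\in\mathcal A}\langle A,T\rangle$, where
$$\mathcal A=\{A:\|A\|_F\le1,\ N_j^*(A)\le1/\delta\}$$
and $N_j^*$ is the dual norm. So the $j$-th term in $\mathcal E_2$ equals
$$X_j=\max_{A\in\mathcal A}\frac1n\sum_i|\langle A,H_j(x_i^\circ)\rangle| .$$
For fixed $A$, each summand has mean at most 1. Symmetrization and the Ledoux–Talagrand contraction inequality give
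$$\mathbb EX_j\le1+2\delta^{-1}\,\mathbb EN_j(Y_j),\qquad Y_j=\frac1n\sum_i\epsilon_iH_j(x_i^\circ),$$
where the $\epsilon_i$ are independent uniform signs. It suffices to prove $\mathbb EN_j(Y_j)\le\delta/2$ for $1\le j\le2\ell$. Then $\sum_j\mathbb EX_j\le4\ell$, and Markov's inequality bounds the failure probability of $\mathcal E_2$ by $0.004$.

*Sparse choice.* Given the signs, each of the $d^j$ entries of $Y_j$ is a Gaussian polynomial of degree $j$ with second moment at most $1/n$. Hypercontractivity with $p=2+\log d$ gives
$$\mathbb EN_j(Y_j)\le s^{j/2}d^{j/p}p^{j/2}n^{-1/2}\le C(s\log d)^\ell/\sqrt n .$$

*Dense choice.* Write $x=(u_1+\dots+u_j)/\sqrt j$ with independent $u_a\sim N(0,I_d)$. Then
$$\mathbb E[u_1\otimes\dots\otimes u_j\mid x]=j^{-j/2}\sqrt{j!}\;H_j(x).\tag{3}$$
To see this, note that both sides are symmetric, so it is enough to pair them with $v^{\otimes j}$ for unit $v$. The left side then becomes a function of $z=\langle x,v\rangle$. By Gaussian integration by parts, its coefficient on $h_b(z)$ is $j^{-j/2}\,\mathbb Eh_b^{(j)}(Z)$. This equals $j^{-j/2}\sqrt{j!}$ if $b=j$ and zero otherwise, which proves (3).

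By (3) and Jensen's inequality, $\mathbb EN_j(Y_j)\le\frac Cn\,\mathbb E\|\sum_iW_i\|_{\rm op}$. Here the $W_i$ are independent flattened copies of $u_1\otimes\dots\otimes u_j$, and the signs have been absorbed into $u_1$.

We use [Tro16, Theorem I]: for independent centered $d_1\times d_2$ matrices $W_i$ with sum $W$,
$$\mathbb E\|W\|_{\rm op}\le C\sqrt{\mathsf v\log(d_1+d_2)}+C\,\mathsf L\log(d_1+d_2),$$
where $\mathsf v=\max(\|\mathbb EWW^\top\|_{\rm op},\|\mathbb EW^\top W\|_{\rm op})$ and $\mathsf L^2=\mathbb E\max_i\|W_i\|_{\rm op}^2$.

In our case $\mathsf v=nd^{\lceil j/2\rceil}\le nd^\ell$. Each $\|W_i\|_{\rm op}$ is a product of $j$ norms of Gaussian vectors, so $\mathsf L\le C(d+\log n)^\ell$. Therefore
$$\mathbb EN_j(Y_j)\le C\sqrt{\frac{d^\ell\log d}{n}}+C\,\frac{(d+\log n)^\ell\log d}{n}.$$

For both choices the bound is at most $\delta/2$ when $C'$ is large. ∎

## 3. The algorithm

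With $\mu$ and $\theta_0$ from Lemma 5, define in order
$$\lambda=\frac{\theta_0}{2000\,\ell\,3^\ell},\qquad F=\frac2\lambda,\qquad\delta=\frac{\mu}{2F},\qquad\omega=\frac\mu{4\ell},$$
$$c=\frac{\omega}{4F},\qquad\theta=\min(\theta_0,c^2/4),\qquad A_0=1+\lceil c^{-2}\rceil .$$
None of these depends on $s$.

### 3.1 One step

The procedure $\mathrm{Step}(b,\rho,s')$ takes a candidate $b$, a radius $\rho$ and a sparsity level $s'\le s$.

**Outlier update.** Put $r_i=(y_i-\langle x_i,b\rangle)/\rho$ and
$$T_j(\gamma)=\frac1n\sum_{i=1}^n(1-\gamma_i)\,c_j(r_i)H_j(x_i).$$
Minimize the convex function
$$\frac1n\sum_{i=1}^n\gamma_i+\lambda\sum_{j=1}^{2\ell}\Big(\|S_j\|_F+\delta^{-1}N_j\big(T_j(\gamma)-S_j\big)\Big)\tag{4}$$
over $\gamma\in[0,1]^n$ and tensors $S_j$, to additive accuracy $\theta_0/2$.

**Coefficient update.** View each $S_j$ as a $d\times d^{j-1}$ matrix and compute a singular value decomposition. For every left singular vector $u$ with singular value at least $\omega/2$, form $u'$ by keeping the $(A_0-1)s'$ entries of $u$ of largest magnitude. Output $b$ and all the vectors $b\pm c\rho u'$.

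The point $\gamma\equiv1$, $S_j=0$ has objective value 1. So the computed solution always satisfies
$$\sum_j\|S_j\|_F\le F,\qquad\sum_jN_j\big(T_j(\gamma)-S_j\big)\le\delta F=\mu/2.\tag{5}$$
In particular, Step outputs at most $1+8F^2/\omega^2$ vectors.

**Lemma 7 (contraction).** Assume $\mathcal E_1(s,\varepsilon_0)\cap\mathcal E_2$. Suppose $\beta-b$ is $s'$-sparse, $\|\beta-b\|\le\rho$ and $\sigma\le\theta_0\rho$. Then some output $b'$ of $\mathrm{Step}(b,\rho,s')$ satisfies $\|\beta-b'\|\le(1-\theta)\rho$, and $\beta-b'$ is $A_0s'$-sparse.

*Proof.* The sparsity claim holds for every output. Let $\Delta=\beta-b$. If $\|\Delta\|\le(1-\theta)\rho$, take $b'=b$. Otherwise put $v=\Delta/\|\Delta\|$ and $z_i=\langle x_i,v\rangle$.

*Almost all inliers are kept.* Let $\gamma'$ equal $0$ on $G$ and agree with $\gamma$ elsewhere. Then
$$T_j(\gamma')-T_j(\gamma)=\frac1n\sum_{i\in G}\gamma_ic_j(r_i)H_j(x_i).$$
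This sum involves only pool vectors, with coefficients bounded by $3^\ell$. On $\mathcal E_2$,
$$\lambda\sum_j\|T_j(\gamma')-T_j(\gamma)\|_{(j)}\le\lambda\,3^\ell\cdot1000\,\ell=\theta_0/2 .$$
Passing to $\gamma'$ and reoptimizing the $S_j$ therefore raises the second term of (4) by at most $\theta_0/2$. It lowers the first term by $\frac1n\sum_{i\in G}\gamma_i$. Near-optimality gives $\sum_{i\in G}\gamma_i\le\theta_0n$.

*The true direction has a large score.* For $i\in G$ we have $r_i=(\|\Delta\|/\rho)z_i+\xi_i/\rho$. So Lemma 5 applies with $e_i=|\xi_i|/\rho$. By Lemma 4(a),
$$1+\mu\le\frac1n\sum_i(1-\gamma_i)f(r_i,z_i)=\frac1n\sum_i(1-\gamma_i)+\sum_j\langle T_j(\gamma),v^{\otimes j}\rangle .$$
The first term on the right is at most 1. By (2) and (5), $\sum_j\langle S_j,v^{\otimes j}\rangle\ge\mu/2$. Hence $\langle S_j,v^{\otimes j}\rangle\ge\omega$ for some $j$.

*A singular vector correlates with it.* Let $\varsigma_a$ and $u_a$ be the singular values and left singular vectors of this $S_j$. Then
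$$\sum_a\varsigma_a^2\langle u_a,v\rangle^2=\|S_j^\top v\|^2\ge\omega^2 .$$
The terms with $\varsigma_a<\omega/2$ contribute at most $\omega^2/4$, and $\sum_a\varsigma_a^2\le F^2$. So some retained vector $u$ has $|\langle u,v\rangle|\ge\omega/(2F)=2c$. Truncation costs at most
$$|\langle u-u',v\rangle|\le\|u-u'\|_\infty\|v\|_1\le\sqrt{\frac{s'}{(A_0-1)s'}}\le c .$$

Choose the sign of $u'$ so that $\langle u',v\rangle\ge c$. Since $\theta\le1/4$ and $\theta\le c^2/4$,
$$\|\Delta-c\rho u'\|^2\le\rho^2\big(1-2c^2(1-\theta)+c^2\big)\le\rho^2(1-c^2/2)\le(1-\theta)^2\rho^2.\qquad∎$$

### 3.2 Pruning

Let $J=\lfloor1/\alpha\rfloor+1$. Choose $\zeta>0$ with $J(\alpha-3J\zeta)>1$, and put $\Lambda=4/\zeta^2$.

**Lemma 8.** Assume $\mathcal E_1(2k,\zeta/2)$, and let $\rho\ge\sigma$. Let $L$ be a finite list of $k$-sparse vectors containing some $b^*$ with $\|b^*-\beta\|\le\rho$. By solving $|L|$ linear programs, one can find a sublist of size at most $\lfloor1/\alpha\rfloor$ containing a vector within $(\Lambda+1)\rho$ of $\beta$.

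*Proof.* Let $I_b=\{i:|y_i-\langle x_i,b\rangle|\le2\rho/\zeta\}$. Call two vectors *far* if their distance exceeds $\Lambda\rho$. Call $b\in L$ *certified* if there are weights $w_i\in[0,1]$, $i\in I_b$, such that
$$\sum_{i\in I_b}w_i\ge(\alpha-3\zeta)n,\qquad\sum_{i\in I_b\cap I_{b'}}w_i\le2\zeta n\quad\text{for all $b'\in L$ far from $b$}.$$
Output a maximal family of pairwise far certified vectors.

To bound the error, it suffices to show that $b^*$ is certified. Let $w$ be the indicator of
$$G'=\{i\in G:\ |\xi_i|\le\rho/\zeta,\ |\langle x_i,\beta-b^*\rangle|\le\rho/\zeta\}\subseteq I_{b^*}.$$
The first condition removes at most $\zeta n$ indices of $G$. On $\mathcal E_1$ the second removes at most $(\Pr(|Z|>1/\zeta)+\zeta)n\le2\zeta n$.

Now let $b'$ be far from $b^*$, and let $v$ be the unit vector along $b'-b^*$. Every $i\in G'\cap I_{b'}$ satisfies $|\langle x_i,v\rangle|\le4/(\zeta\Lambda)=\zeta$. On $\mathcal E_1$ there are at most $2\zeta n$ such indices. So $b^*$ is certified.

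To bound the size, suppose there were $J$ pairwise far certified vectors. For each such $b$, remove from $I_b$ the sets $I_{b'}$ of the other $J-1$. The resulting sets are disjoint. Each has size at least $(\alpha-3\zeta-2(J-1)\zeta)n\ge(\alpha-3J\zeta)n$. Their total size exceeds $n$, a contradiction. ∎

This lemma applies to a $\sigma$-net of all $k$-sparse vectors of norm at most $R$. So $O(\min(k\log d,d))$ samples suffice with unlimited computation.

### 3.3 Proof of Theorem 1

Choose a constant integer $t_0$ with $2(\Lambda+1)(1-\theta)^{t_0}\le1/2$. Put
$$s=2kA_0^{t_0},\qquad\varepsilon=\min(\varepsilon_0,\zeta/2),\qquad C_1=\theta_0^{-1}(1-\theta)^{-t_0}.$$
Use the norms corresponding to the smaller of the two sample bounds. Since $s=O(k)$, Lemma 6 gives $\mathcal E_1(s,\varepsilon)\cap\mathcal E_2$ with probability at least $0.99$. The rest of the argument is deterministic.

We maintain a list of at most $\lfloor1/\alpha\rfloor$ vectors, all $k$-sparse, one of which is within $R$ of $\beta$. Start with $\{0\}$. While $R\ge C_1\sigma$, perform the following round.

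1. For $t=0,\dots,t_0-1$, replace every $b$ in the list by the outputs of $\mathrm{Step}\big(b,(1-\theta)^tR,2kA_0^t\big)$.
2. In each vector, keep the $k$ entries of largest magnitude.
3. Prune by Lemma 8 with $\rho=2(1-\theta)^{t_0}R$, and then halve $R$.

By Lemma 7, step 1 produces a list of constant size containing a vector $b$ within $(1-\theta)^{t_0}R$ of $\beta$. Step 2 moves $b$ by at most $\|b-\beta\|$, because $\beta$ is $k$-sparse. So Lemma 8 applies. It leaves a vector within $(\Lambda+1)\rho$ of $\beta$, and this is at most half the old radius. The invariant is preserved.

After $O(\log(2+R/\sigma))$ rounds the radius is below $C_1\sigma$. ∎

## 4. Lower bounds

### 4.1 Matching $2\ell-1$ conditional moments

Let $\varphi_\sigma$ be the $N(0,\sigma^2)$ density. The clean joint density of $z=\langle x,v\rangle$ and $y$ is $p_0(z,y)=\varphi(z)\varphi_\sigma(y-z)$.

**Lemma 9.** There is a probability density $P(z,y)$, with $y$-marginal $q>0$, such that:

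1. $P(z,y)\ge a(z)p_0(z,y)$ for a function $0\le a\le1$ with $\mathbb Ea(Z)>\alpha$. In the additive model $a$ is constant.
2. $\int h_j(z)P(z,y)\,dz=0$ for all $y$ and all $1\le j\le2\ell-1$.
3. $\displaystyle\iint\frac{P(z,y)^2}{\varphi(z)q(y)}\,dz\,dy<\infty$.

*Proof.* Let $m=\ell-1$ and $\mathbf h=(h_0,\dots,h_m)^\top$. For a function $0\le a\le 1$, put
$$M_a(y)=\int a(z)p_0(z,y)\,\mathbf h(z)\mathbf h(z)^\top dz .$$

*Choice of $a$.* Let $a_0\equiv\alpha$ in the additive model or when $m=0$. Otherwise let $a_0$ attain $\Gamma_m(\alpha)$. By the definition of $\ell$,
$$\int\operatorname{tr}M_{a_0}(y)\,dy=\Gamma_m(\alpha)\le1 .$$
If $m\ge1$, then $M_{a_0}(y)$ is positive definite of size at least two, so its operator norm is strictly less than its trace. If $m=0$, then $\Gamma_0(\alpha)=\alpha<1$. In both cases $\int\|M_{a_0}(y)\|_{\rm op}\,dy<1$.

Put $a=a_0+t(1-a_0)$. This raises the last integral by at most $t(m+1)$. So for small $t>0$ we have $\mathbb Ea(Z)>\alpha$ and
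$$I:=\int\|M_a(y)\|_{\rm op}\,dy<1 .$$

*Choice of $q$.* Let $\varepsilon=(1-I)/(I+2m+2)$ and
$$q(y)=(1+\varepsilon)\|M_a(y)\|_{\rm op}+\varepsilon\int p_0(z,y)K_{2m+1}(z)\,dz .$$
This is a probability density. On polynomials $\psi$ of degree at most $2m+1$, define
$$\mathcal L_y(\psi)=\mathbb E\psi(Z)-\frac1{q(y)}\int a(z)p_0(z,y)\psi(z)\,dz .$$
Since $|h_j|\le K_{2m+1}$ for $j\le2m+1$, we have $|\mathcal L_y(h_j)|\le1+1/\varepsilon$. Since $q\ge(1+\varepsilon)\|M_a\|_{\rm op}$, we have
$$\mathcal L_y(\psi^2)\ge\frac{\varepsilon}{1+\varepsilon}\,\mathbb E\psi(Z)^2\qquad(\deg\psi\le m).$$
Thus all the $\mathcal L_y$ lie in one compact subset of the open set
$$\mathcal U=\{\mathcal L:\ \mathcal L(\psi^2)>0\text{ for all nonzero $\psi$ of degree at most }m\}.$$

*The outlier density.* Let $\mathcal C$ be the convex cone of functionals $\psi\mapsto\int\psi\nu$, where $\nu\ge0$ is bounded and compactly supported.

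Suppose $\mathcal L\notin\overline{\mathcal C}$. Separation gives a polynomial $\psi$ of degree at most $2m+1$ with $\psi\ge0$ on $\mathbb R$ and $\mathcal L(\psi)<0$. Such a $\psi$ is a sum of squares of polynomials of degree at most $m$, so $\mathcal L\notin\mathcal U$. Hence $\mathcal U\subseteq\overline{\mathcal C}$. Since $\mathcal U$ is open and $\mathcal C$ is convex, $\mathcal U\subseteq\operatorname{int}\mathcal C$.

By compactness, finitely many simplices with vertices in $\mathcal C$ cover all the $\mathcal L_y$. Fix a representing density for each vertex, and use barycentric coordinates in the first simplex containing $\mathcal L_y$. This gives functions $\nu_y\ge0$, measurable in $y$, with $\mathcal L_y(\psi)=\int\psi\nu_y$. They are uniformly bounded and have a common compact support.

Set
$$P(z,y)=a(z)p_0(z,y)+q(y)\nu_y(z).$$
Then $\int\psi(z)P(z,y)\,dz=q(y)\,\mathbb E\psi(Z)$ whenever $\deg\psi\le2m+1=2\ell-1$. This proves that the marginal is $q$, and it proves properties 1 and 2.

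For property 3, note that $q(y)\ge\varepsilon p_0(y)$, where $p_0(y)$ is the clean marginal. Therefore
$$\iint\frac{P^2}{\varphi q}\le\frac2\varepsilon\iint\frac{p_0(z,y)^2}{\varphi(z)p_0(y)}+2\sup_y\int\frac{\nu_y^2}{\varphi}.$$
The Gaussian double integral equals $1+\sigma^{-2}$, and the supremum is finite. ∎

### 4.2 Proof of Theorem 2

Define $P_v$ by drawing $(z,y)\sim P$ and setting $x=zv+x^\perp$, where $x^\perp$ is an independent standard Gaussian vector in $v^\perp$. Let $Q=N(0,I_d)\otimes q$.

**(a)** By property 1, a sample from $P_v$ can be generated as follows. Draw a clean sample and keep it with probability $a(\langle x,v\rangle)$. Otherwise replace it by a draw from the normalized remainder of $P_v$.

By the law of large numbers, with probability tending to one, at least $\lceil\alpha n\rceil$ samples are kept and the total absolute noise is at most $\sigma n$. Let $G$ consist of the first $\lceil\alpha n\rceil$ kept samples. In the strong model, the pool is the set of all $n$ clean covariates. In the additive model $a$ is constant, so the covariates in $G$ are independent standard Gaussians and form the pool.

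**Correlations.** Let $L_v=dP_v/dQ$. By property 3 it lies in $L^2(Q)$, and
$$L_v(x,y)=\sum_{j\ge0}\mathbb E_P[h_j(z)\mid y]\;h_j(\langle x,v\rangle).$$
Put $\chi_j=\mathbb E_{y\sim q}\big(\mathbb E_P[h_j(z)\mid y]^2\big)$ and $\chi=\sum_{j\ge1}\chi_j<\infty$. Property 2 and Hermite orthogonality give
$$\langle L_v-1,L_{v'}-1\rangle_Q=\sum_{j\ge2\ell}\chi_j\langle v,v'\rangle^j .\tag{6}$$

**The prior.** Let $k'=\lfloor\sqrt\kappa\rfloor\ge\sqrt\kappa/2$. Split the first $k'^2$ coordinates into $k'$ blocks of size $k'$. To draw $v\sim\pi$, choose one coordinate uniformly from each block and give it the value $1/\sqrt{k'}$.

For any fixed $v'$ in the support, $t=\langle v,v'\rangle\in[0,1]$ satisfies $k't\sim\mathrm{Bin}(k',1/k')$. The factorial moments of this binomial are at most 1. So its $p$-th moment is at most the $p$-th Bell number, and
$$\mathbb E\,t^p\le(p/k')^p\qquad(p=1,2,\dots).\tag{7}$$

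**(b)** Fix a query $\psi$, and let $A=\{v:\mathbb E_{P_v}\psi-\mathbb E_Q\psi>\tau\}$. Suppose $\pi(A)>0$. Cauchy–Schwarz, (6), Jensen's inequality and (7) give
$$\tau^2\le\big\|\mathbb E[L_v-1\mid v\in A]\big\|_Q^2\le\chi\,\mathbb E[t^{2\ell}\mid v,v'\in A]\le\chi\,\pi(A)^{-4\ell/p}(p/k')^{2\ell}.$$
For a suitable $C$, the assumption on $\tau$ gives $\tau^2\ge\chi e^{4\ell}(p/k')^{2\ell}$. Hence $\pi(A)\le e^{-p}$. The same holds for $-\psi$.

Let the oracle answer $\mathbb E_Q\psi$ whenever that answer is valid. Fix the algorithm's randomness. Outside a set of $v$ of prior mass $2Be^{-p}$, it receives only these answers, and so it outputs one fixed list.

Any two unit vectors in a ball of radius $1/2$ have inner product at least $1/2$. By (7), such a ball has prior mass at most $(2p/k')^p\le e^{-p}$. The success probability is therefore at most $3Be^{-p}$.

**(c)** Project $d\mathbb P/d\mathbb Q$ onto the functions of degree at most $D$ in the covariates. By Hermite orthogonality, with $\chi_0=1$, the squared norm of the projection is
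$$\sum_{j_1+\dots+j_n\le D}\chi_{j_1}\cdots\chi_{j_n}\,\mathbb E\,t^{j_1+\dots+j_n}.$$
A nonvanishing term with $r$ nonzero indices has $2\ell r\le\sum_ij_i\le D$. By (7), the sum is at most
$$\sum_{r\ge0}\binom nr\chi^r(D/k')^{2\ell r}\le\exp\big(n\chi(D/k')^{2\ell}\big).$$
Subtract the constant term and apply Cauchy–Schwarz. ∎

Part (c) concerns testing, and for small $\sigma$ a list decoder yields a test. Let $C$ be the decoder's error constant and $u=(C+1)\sigma$. Under $P_v$, a vector $b$ within $C\sigma$ of $v$ satisfies $\Pr(|y-\langle x,b\rangle|\le u)\ge\alpha/2$. Under $Q$, this probability is at most $2u$ for every $b$ with $\|b\|\ge1/2$. A constant number of fresh samples separates the two cases.

### 4.3 Proof of Theorem 3

Let $t=\sqrt{2\log2}$, so that $\Pr(|Z|>t)=\eta_*$ and
$$\int_0^tz\varphi(z)\,dz=\int_t^\infty z\varphi(z)\,dz=\varphi(t).$$
Let $W$ be independent of $Z$, with density $w\varphi(w)/\varphi(t)$ on $(0,t)$. Put
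$$Y_0=\begin{cases}Z,&|Z|\le t,\\-\operatorname{sign}(Z)\,W,&|Z|>t,\end{cases}$$
and let $Y$ be $Y_0$ plus independent $N(0,\sigma^2)$ noise. For every bounded $\psi$,
$$\mathbb E[Z\psi(Y_0)]=\int_0^tz\varphi(z)\big(\psi(z)-\psi(-z)\big)dz-\varphi(t)\,\mathbb E[\psi(W)-\psi(-W)]=0 .$$
Hence $\mathbb E[Z\mid Y]=0$. This is property 2 of Lemma 9 with $\ell=1$.

Since $|Y_0|\le t$, the conditional density of $Y$ given $Z$, divided by the marginal density of $Y$, is at most
$$\sup_{|u|,|u'|\le t}\frac{\varphi_\sigma(y-u)}{\varphi_\sigma(y-u')}\le e^{2t(|y|+t)/\sigma^2}.$$
This has finite expectation, which is property 3.

The proofs of (b) and (c) used only these two properties. In the resulting $P_v$ the covariate is exactly standard Gaussian, and the response is corrupted only when $|\langle x,v\rangle|>t$. ∎

## 5. The exponent under strong contamination

**Finiteness and asymptotics.** Let $m\ge1$. The Hermite recurrence and the Christoffel–Darboux formula give
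$$(\varphi K_m)'=-\sqrt{m+1}\,\varphi\,h_mh_{m+1},\qquad K_m=(m+1)(h_m^2+h_{m+1}^2)-z\sqrt{m+1}\,h_mh_{m+1}.$$
The second identity implies $K_m\ge(2\sqrt{m+1}-|z|)\sqrt{m+1}\,|h_mh_{m+1}|$. So $|(\log(\varphi K_m))'|\le1/\sqrt m$ for $|z|\le\sqrt m$. On that interval,
$$\Big|\log\frac{K_m(z)}{K_m(0)}-\frac{z^2}2\Big|\le\frac{|z|}{\sqrt m}.$$
Outside it, $K_m(z)\ge1+z^2\ge m+1\ge K_m(0)$. Consequently
$$\Gamma_m(\alpha)\ge\alpha K_m(0)e^{-1/(2m)},\qquad K_m(0)=\sum_{j\le m/2}\binom{2j}j4^{-j}\sim\sqrt{2m/\pi}.$$
Thus $\ell(\alpha)$ is finite.

Let $t=\Phi^{-1}((1+\alpha)/2)$. When $t\le1$, the choice $a=\mathbf 1_{[-t,t]}$ gives $\Gamma_m(\alpha)\le\alpha K_m(0)e^{t^2/2+t}$. Together the two bounds show that $\ell(\alpha)\sim\pi/(2\alpha^2)$ as $\alpha\to0$.

**The first five thresholds.** Write $u=z^2$. For $m=1,\dots,5$, the derivatives $dK_m/du$ are
$$1,\qquad u,\qquad\frac{(u-1)^2+2}2,\qquad\frac{u\,((u-3)^2+6)}6,\qquad\frac{(u^2-6u+5)^2+8u^2+20}{24}.$$
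So these $K_m$ increase with $|z|$, and the minimizer is $a=\mathbf 1_{[-t,t]}$. Integration gives
$$\Gamma_m(\alpha)=(m+1)\alpha-2\varphi(t)G_m(t),$$
with $G_m$ as in the table. Each entry can be checked from the identity $K_m(t)=m+1-G_m'(t)+tG_m(t)$.

| $m$ | $G_m(t)$ | $1-\alpha$ at the root of $\Gamma_m(\alpha)=1$ |
|---|---|---|
| 1 | $t$ | $0.2615$ |
| 2 | $(3t+t^3)/2$ | $0.3590$ |
| 3 | $(15t+2t^3+t^5)/6$ | $0.4306$ |
| 4 | $(75t+25t^3-t^5+t^7)/24$ | $0.4808$ |
| 5 | $(495t+90t^3+48t^5-6t^7+t^9)/120$ | $0.521$ |

The roots are unique because $\Gamma_m$ is strictly increasing in $\alpha$. The last column is rounded.

In particular, $\Gamma_4(1/2)\approx0.959$ and $\Gamma_5(1/2)\approx1.052$. So under strong contamination, $\tilde O(d^5)$ samples suffice in polynomial time for every corrupted fraction below $1/2$. For fractions close to $1/2$, SQ and low-degree algorithms cannot achieve a smaller exponent.
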